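# A Tagged Particle in One-Dimensional Asymmetric Exclusion Processes with Overtaking

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a tagged particle in a finite-range exclusion process on $\mathbb Z$ in equilibrium, when the jumps have a nonzero drift and are not restricted to nearest neighbors. We prove a functional central limit theorem for its displacement, together with convergence of the variance. This was the remaining case in dimension one. The limit is a sum of two independent Brownian motions, one produced by the initial configuration and one by overtaking. The proof places the particles in ordered cups, colors a block of them, and controls a corrector through a weighted sum of the colored cups.

## 1. Introduction

In an exclusion process on $\mathbb Z$, each particle attempts jumps of size $z$ at rate $p(z)$, and an attempt succeeds only if its target is empty. We start the system in equilibrium with density $\rho$, tag a particle at the origin, and write $X_t$ for its position. When $p$ allows jumps longer than one step, particles can overtake each other. This article concerns the fluctuations of $X_t$ when overtaking is possible and the drift $b=\sum_z zp(z)$ is not zero.

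The tagged particle problem is classical. The environment seen from the particle is stationary and ergodic, so $X_t/t\to(1-\rho)b$ [Sa]. Kipnis and Varadhan [KV] proved an invariance principle for symmetric $p$, outside the one-dimensional nearest-neighbor case. Varadhan [V] extended it to $b=0$. Sethuraman, Varadhan and Yau [SVY] treated a nonzero drift in dimensions $d\ge3$. The book [KLO] gives an account of these results.

Nearest-neighbor jumps on $\mathbb Z$ behave differently, because the particles keep their order. For symmetric rates the fluctuations have size $t^{1/4}$ [A]. For $b\ne0$, Kipnis [K] proved a central limit theorem by viewing the gaps as a series of queues. The limiting variance is $(1-\rho)|b|$, and it comes entirely from the initial configuration; see [FF, G].

Neither method applies in dimension one with both a drift and overtaking. The gaps are no longer a series of queues. The centered local drift of the tagged particle has infinite $H_{-1}$ norm, and the graded sector estimates of [SVY] need $d\ge3$. Sethuraman [Se1] showed that the variance is of diffusive order in the sense of Laplace transforms. The central limit theorem is listed as open in the recent notes [Se2, Section 10.5].

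We prove this central limit theorem in functional form, for every finite-range $p$ and every $\rho\in(0,1)$. The limiting variance is
$$\sigma^2=(1-\rho)|b|+D/\rho^2 ,$$
where $D>0$ is the diffusion constant of the rank of the tagged particle among the other particles.

Our argument resembles a device of Wang [W], introduced for a driven particle in a symmetric exclusion process with removals. There, particles sit in cups that are stirred independently of their contents. Finitely many cups are colored, and a priori estimates come from the sum of the positions of the colored cups. Stirring and regeneration are not available for asymmetric rates, and we use a different choice of cups. We put one cup under each particle and require the cups to keep their order, so that overtaking permutes their contents. We then color about $\sqrt t$ consecutive particles. The sum of the indices of the colored cups changes only through crossings at the two ends of the block. This estimate takes the place of a sector condition.

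Two other lines of work enter. First, the rank is a random walk in a dynamic environment, although it has no randomness of its own once the unlabeled process is given. We prove sublinearity of its corrector by spatial averaging, as is done for space-time ergodic media in [LOY, ACDS, B]. Exchanging colors with the help of a hole goes back to Quastel [Q], and averages over many tagged particles appear in [R]. Second, we pass from the rank to the position through the current, as in [FF, G]. The estimate needed there is a standard Boltzmann–Gibbs bound in the spirit of [GJ], and we include its proof.

## 2. Notations and Main Results

Let $\mathcal N_{x,z}$ be independent Poisson processes of rates $p(z)$. When $\mathcal N_{x,z}$ rings, the particle at $x$, if there is one, moves to $x+z$ provided that site is empty. This defines the configuration $\eta_t\in\{0,1\}^{\mathbb Z}$. We write $\bar{\mathbb P}$ for the law of the system started from the Bernoulli product measure $\nu_\rho$, and
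$$\mathbb P=\bar{\mathbb P}(\,\cdot\mid\eta_0(0)=1).$$
With $\bar p(z)=\frac12(p(z)+p(-z))$, our assumptions are the following.

- **A1** (Finite Range) $p(0)=0$, and $p(z)=0$ for $|z|>R$.
- **A2** (Overtaking) The set $\{z:\bar p(z)>0\}$ generates $\mathbb Z$ and is not $\{-1,1\}$.
- **A3** (Equilibrium) $0<\rho<1$, and the system has law $\mathbb P$.

We set
$$b=\sum_z zp(z),\qquad v=(1-\rho)b,\qquad v_c=(1-2\rho)b .$$
Constants $C$ depend only on $p$ and $\rho$, and constants $C_q$ also on an exponent $q$.

Let $\theta_y\eta=\eta(\cdot+y)$, and let $\eta^{x,y}$ be $\eta$ with the values at $x$ and $y$ exchanged. The environment process $\xi_t=\theta_{X_t}\eta_t$ lives on $\Omega=\{\xi:\xi(0)=1\}$ and starts from $\mu=\nu_\rho(\cdot\mid\Omega)$.

A *move* is a pair $\alpha=(x,z)$ with $\bar p(z)>0$ and $x+z\ne0$. It is *admissible* in $\xi$ if $\xi(x)=1$ and $\xi(x+z)=0$. Its result and its rate are
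$$\alpha\xi=\begin{cases}\xi^{x,x+z},&x\ne0,\\ \theta_z(\xi^{0,z}),&x=0,\end{cases}\qquad c_\alpha(\xi)=p(z)\,\xi(x)(1-\xi(x+z)).$$
With $\nabla u(\alpha,\xi)=u(\alpha\xi)-u(\xi)$, the generator of $\xi_t$ acts on local functions by
$$Lu(\xi)=\sum_\alpha c_\alpha(\xi)\,\nabla u(\alpha,\xi).$$

We use the following standard facts ([Sa], [L, Part III], [KLO, Chapters 5 and 6]). Both $\eta_t$ and $\xi_t$ are Feller processes, and local functions form a core for their generators. The measure $\nu_\rho$ is invariant for $\eta_t$. The measure $\mu$ is invariant and ergodic for $\xi_t$.

The *rank* $N_t$ is the number of particles that are to the right of the tagged particle at time $0$ and to its left at time $t$, minus the number for which the opposite holds. The centered initial height $h_0$ is defined by
$$h_0(0)=0,\qquad h_0(x)-h_0(x-1)=\eta_0(x)-\rho .$$
Below, $B$ is a standard Brownian motion, and $\Rightarrow$ denotes weak convergence in the Skorokhod space of paths on $[0,1]$.

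Our first theorem is the invariance principle for the displacement.

**Theorem 2.1.** *Assume A1–A3. There is a constant $D=D(p,\rho)\in(0,\infty)$ such that*
$$\Big(\frac{X_{nt}-vnt}{\sqrt n}\Big)_{t\in[0,1]}\Longrightarrow\sigma B,\qquad \sigma^2=(1-\rho)|b|+\frac{D}{\rho^2}.$$
*Moreover, $\operatorname{Var}(X_t)/t\to\sigma^2$.*

The second theorem identifies $D$ as the diffusion constant of the rank. It also shows that the rank is asymptotically independent of the initial configuration.

**Theorem 2.2.** *Assume A1–A3. For every bounded Lipschitz function $\Theta$ on the path space,*
$$\mathbb E\Big[\Theta\big(n^{-1/2}N_{n\cdot}\big)\,\Big|\,\eta_0\Big]\longrightarrow E\big[\Theta(\sqrt D\,B)\big]\quad\text{in probability.}$$
*In addition, $D(p,\rho)\ge D(\bar p,\rho)>0$.*

The third theorem separates the two sources of fluctuation.

**Theorem 2.3.** *Assume A1–A3. Then*
$$\frac1{\sqrt n}\sup_{t\le n}\Big|X_t-vt-\frac{N_t-h_0(\lfloor\rho bt\rfloor)}{\rho}\Big|\longrightarrow0\quad\text{in probability.}$$

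**Remark 1.**

1. If the jumps generate a proper subgroup of $\mathbb Z$, the tagged particle sees only that subgroup, and we can rescale. Together with [A] and [K], Theorem 2.1 therefore covers every nonzero finite-range $p$ on $\mathbb Z$. For $b=0$ its invariance principle is that of [KV, V].
2. Given $\eta_0$, the displacement centered by $vt-\rho^{-1}h_0(\lfloor\rho bt\rfloor)$ is still diffusive, with variance $D/\rho^2$. For nearest-neighbor jumps $N_t\equiv0$, and this part vanishes.
3. The theorems give $\sigma^2\ge(1-\rho)|b|+\bar\sigma^2$, where $\bar\sigma^2$ is the self-diffusion constant of the symmetric process with rates $\bar p$.

Section 3 introduces the cups and the color scheme. It also shows that passing the tag to the next cup has a bounded cost in terms of the Dirichlet form. Section 4 constructs a corrector for $N_t$, proves that it is sublinear, and deduces Theorem 2.2. Section 5 estimates the current and proves Theorems 2.3 and 2.1.

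## 3. Auxiliary Process and Color Scheme

Label the particles by $\mathbb Z$ in their initial order, with label $0$ for the tagged one. Let $X^i_t$ be the position of particle $i$. For $i<j$ put $I_t(i,j)=\mathbf 1\{X^i_t>X^j_t\}$, and define
$$N^i_t=\sum_{j>i}I_t(i,j)-\sum_{j<i}I_t(j,i),\qquad \pi_t(i)=i+N^i_t .\tag{3.1}$$
Thus $N^0_t=N_t$.

Almost surely, for every $t$, there are cuts $(x,x+1)$ arbitrarily far in both directions that no jump attempted before time $t$ crosses. Between two such cuts lie finitely many particles with consecutive labels, and $\pi_t$ relabels them in the order of their positions at time $t$. Hence the sums in (3.1) are finite, $\pi_t$ is a permutation of $\mathbb Z$, and $\pi_t(i)<\pi_t(j)$ exactly when $X^i_t<X^j_t$.

We say that particle $i$ sits in *cup* $\pi_t(i)$. The cups never pass one another. A jump over $k$ particles permutes the contents of $k+1$ consecutive cups.

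Let $T\xi=\theta_y\xi$, where $y$ is the first occupied site to the right of $0$. Under $\mu$ the gaps between particles are i.i.d., so $T$ is invertible, preserves $\mu$, and is ergodic. The environment $\xi^i_t=\theta_{X^i_t}\eta_t$ of particle $i$ satisfies
$$\xi^i_t=T^{\pi_t(i)-\pi_t(0)}\xi_t .\tag{3.2}$$
The configuration $\xi^i_0=T^i\xi_0$ has law $\mu$, and the clocks are translation invariant and independent of $\eta_0$. So every particle is a tagged particle in equilibrium. In particular, the law of $(\xi^i,N^i)$ does not depend on $i$.

For the color scheme, fix an integer $K\ge1$. Particles $1,\dots,K$ are blue, and a cup is blue while it holds a blue particle. The weighted sum of the blue cups is
$$W_t=\sum_{k\in\mathbb Z}k\,\mathbf 1\{\text{cup }k\text{ is blue at time }t\}=\sum_{i=1}^K\pi_t(i).$$

We next introduce the martingales of the labeled process. Let $m(\alpha,\xi)$ be the change of rank caused by an admissible move $\alpha=(x,z)$. For $x=0$, it is $\operatorname{sgn}(z)$ times the number of particles strictly between $0$ and $z$. For $x\neq0$, it is $-\operatorname{sgn}(z)$ if the jump passes over $0$, and zero otherwise. The drift of the rank is the local function
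$$g=\sum_\alpha c_\alpha m(\alpha,\cdot)=\sum_zp(z)\operatorname{sgn}(z)\sum_{y}\big[\xi(y)(1-\xi(z))-\xi(-y)(1-\xi(z-y))\big],\tag{3.3}$$
where $y$ runs over the integers strictly between $0$ and $z$.

Let $\mathcal H$ be the Hilbert space of functions $F(\alpha,\xi)$ on admissible pairs, with norm
$$\|F\|_{\mathcal H}^2=\int\sum_\alpha c_\alpha(\xi)F(\alpha,\xi)^2\,d\mu .$$
By invariance of $\mu$, the Dirichlet form of a local function is $\mathcal E(u)=-\langle u,Lu\rangle_\mu=\frac12\|\nabla u\|^2_{\mathcal H}$. For $F\in\mathcal H$ define
$$M^i_t(F)=\sum_{y,z}\int_0^tF\big((y-X^i_{s-},z),\xi^i_{s-}\big)\,\eta_{s-}(y)\big(1-\eta_{s-}(y+z)\big)\,\big(d\mathcal N_{y,z}(s)-p(z)\,ds\big).$$
These are martingales for the common filtration generated by $\eta_0$ and the clocks, and $\mathbb E\,M^i_t(F)^2=t\|F\|_{\mathcal H}^2$. For every local $u$,
$$N^i_t+u(\xi^i_t)-u(\xi^i_0)=M^i_t(m+\nabla u)+\int_0^t(g+Lu)(\xi^i_s)\,ds .\tag{3.4}$$

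Each move $\alpha=(x,z)$ has a reverse $\alpha'$, equal to $(x+z,-z)$ if $x\ne0$ and to $(0,-z)$ if $x=0$. The map $\xi\mapsto\alpha\xi$ permutes the coordinates off the origin, so it preserves $\mu$. It sends the configurations where $\alpha$ is admissible onto those where $\alpha'$ is admissible.

Let $F=\nabla u+\kappa m$, with $u$ local and $\kappa\in\mathbb R$. Then $F(\alpha',\alpha\xi)=-F(\alpha,\xi)$. So the quantity $e(\alpha)=\int F(\alpha,\xi)^2\,\mathbf 1\{\alpha\text{ admissible}\}\,d\mu$ satisfies $e(\alpha)=e(\alpha')$, and
$$\|F\|^2_{\mathcal H}=\sum_{\alpha=(x,z)}\bar p(z)\,e(\alpha).\tag{3.5}$$
In particular, $e(\alpha)\le C\|F\|_{\mathcal H}^2$ for every move, including those with $p(z)=0$.

Let $\mathcal G$ be the graph on $\mathbb Z$ with bonds $\{x,x+z\}$, $\bar p(z)>0$. We need two facts about it.

- **(G1)** Any $x\neq y$ are joined by a path of length at most $C|x-y|$ that stays within a fixed integer distance $C_0$ of the interval between them. To see this, concatenate translates of a path from $0$ to $1$.
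- **(G2)** For any $a\notin\{x,y\}$, there is a path from $x$ to $y$ of length at most $C|x-y|$ that avoids $a$. Indeed, a passage $a+z,\,a,\,a+z'$ with $z'\ne-z$ can be replaced by $a+z,\,a+z+z',\,a+z'$. If $z'=-z$, make two such detours through $a+z''$ with $z''\ne\pm z$. Such a step $z''$ exists by A2.

Recall also that the endpoints of a self-avoiding path of length $k$ can be exchanged by $2k-1$ transpositions along its bonds, with all other sites restored.

The lemma of this section bounds the cost of handing the tag to the next cup. The bound is in $L^1$ because the nearest hole may be far away.

**Lemma 3.1.** *For every local $u$ and every $\kappa\in\mathbb R$,*
$$\int|u(T\xi)-u(\xi)+\kappa|\,d\mu\le C\,\|\nabla u+\kappa m\|_{\mathcal H}.$$

*Proof.* Let $A_{y,w}$ be the event that $y$ is the first occupied site in $(0,\infty)$ and $w$ is the first empty site in $(y+C_0,\infty)$. Then
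$$\mu(A_{y,w})\le C\max(\rho,1-\rho)^w .$$
We construct a sequence of at most $Cw^2$ transpositions along bonds of $\mathcal G$, depending only on $(y,w)$, that exchanges the contents of $0$ and $y$. On $A_{y,w}$ it will never exchange the tagged particle with another particle.

Take a self-avoiding path from $0$ to $y$ as in (G1). It does not contain $w$. Write the exchange of $0$ and $y$ as at most $Cy$ transpositions along this path. Whenever one of them involves the tagged particle, say at $x$, and a neighboring site $x'$, replace it by three operations:

1. Exchange $x'$ and $w$ along a path that avoids $x$.
2. Move the tagged particle to $x'$, which is now empty.
3. Exchange $x$ and $w$ along a path that avoids $x'$.

The net effect is to exchange the contents of $x$ and $x'$ and to return the hole to $w$. By (G2) this takes at most $Cw$ transpositions.

Let $\Psi_k\xi$ be the configuration seen from the tagged particle after $k$ transpositions. Each $\Psi_k$ is a fixed permutation of the coordinates off the origin, so it preserves $\mu$. On $A_{y,w}$, step $k$ either leaves $\Psi_{k-1}\xi$ unchanged or is an admissible move, which is one of at most two fixed moves. The final configuration is $T\xi$, and the rank has increased by one.

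Therefore, on $A_{y,w}$, the quantity $u(T\xi)-u(\xi)+\kappa$ is the sum of the values of $F=\nabla u+\kappa m$ on these moves. By the Cauchy–Schwarz inequality and (3.5), each step contributes at most $C\mu(A_{y,w})^{1/2}\|F\|_{\mathcal H}$ to the integral over $A_{y,w}$. Finally, $\sum_{y<w}w^2\mu(A_{y,w})^{1/2}<\infty$. ∎

## 4. Functional Central Limit Theorem for the Rank

We will write $N_t$ as a martingale minus a corrector. The first three lemmas give a priori bounds and construct the corrector. The last two use the blue cups to show that the corrector is $o(\sqrt t)$.

We begin with a standard consequence of the Feynman–Kac formula (compare [KL, Appendix 1.7]). It is also used in Section 5.

**Lemma 4.1.** *Let $\zeta_s$ be either $\xi_s$ under $\mathbb P$ or $\eta_s$ under $\bar{\mathbb P}$, and let $\mathcal D$ be its Dirichlet form. Let $V_s$, $0\le s\le t$, be functions of a fixed finite set of coordinates, continuous in $s$. Suppose that*
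$$|\langle V_s,f^2\rangle|\le A\,\|f\|_2\,\mathcal D(f)^{1/2}\quad\text{for all local }f,$$
*where the inner product and the norm refer to the invariant measure. Then for $1\le q<\infty$,*
$$\Big\|\int_0^tV_s(\zeta_s)\,ds\Big\|_q\le C_qA\sqrt t .$$

*Proof.* For $\beta\in\mathbb R$ and local $f$,
$$\beta\langle V_s,f^2\rangle-\mathcal D(f)\le\tfrac14\beta^2A^2\|f\|_2^2 .$$
Local functions form a core. So the Feynman–Kac semigroup with the frozen potential $\beta V_s$ has $L^2$ norm at most $e^{r\beta^2A^2/4}$ at time $r$. Approximating $V$ by potentials that are piecewise constant in time gives
$$E\exp\Big(\beta\int_0^tV_s(\zeta_s)\,ds\Big)\le e^{t\beta^2A^2/4}.$$
The moment bounds follow. ∎

Unlike the drift of the position, the drift of the rank has mean zero at every density. This gives it a finite $H_{-1}$ norm.

**Lemma 4.2.** *For local $u$ we have $|\langle g,u\rangle_\mu|\le C\mathcal E(u)^{1/2}$. Moreover,*
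$$\Big\|\int_0^tg(\xi_s)\,ds\Big\|_q\le C_q\sqrt t\quad(t>0),\qquad\|N_t\|_q\le C_q\sqrt t\quad(t\ge1).$$

*Proof.* By (G2), there is a finite set $\Lambda\subset\mathbb Z\setminus\{0\}$, connected in $\mathcal G$, that contains all sites on which $g$ depends. Let $\hat u$ be the conditional expectation of $u$ given the configuration outside $\Lambda$ and the number of particles in $\Lambda$.

By (3.3), $g$ has mean zero for every $\rho\in(0,1)$. The polynomials $\rho^k(1-\rho)^{|\Lambda|-k}$ are linearly independent, so $\hat g=0$. The Poincaré inequality for the finite symmetric exclusion process in $\Lambda$, together with (3.5), gives $\|u-\hat u\|_2\le C\mathcal E(u)^{1/2}$. Hence
$$|\langle g,u\rangle_\mu|=|\langle g,u-\hat u\rangle_\mu|\le C\mathcal E(u)^{1/2}.$$
In the same way,
$$|\langle g,f^2\rangle_\mu|=|\langle g,f^2-\hat f^{\,2}\rangle_\mu|\le C\|f\|_2\,\mathcal E(f)^{1/2},$$
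and Lemma 4.1 bounds the time integral of $g$.

By (3.4), $N_t=M^0_t(m)+\int_0^tg(\xi_s)\,ds$. The martingale has bounded jumps and a bounded jump rate, so its $L^q$ norm is at most $C_q\sqrt t$ for $t\ge1$. ∎

The corrector is obtained as a weak limit. We do not need strong convergence of the resolvents.

**Lemma 4.3.** *There are local functions $u_k$, an element $F\in\mathcal H$, and a function $\gamma\in L^1(\mu)$ of mean zero, such that*
$$g+Lu_k\to0\ \text{ in }L^2(\mu),\qquad m+\nabla u_k\to F\ \text{ in }\mathcal H,\qquad u_k\circ T-u_k\to\gamma\ \text{ in }L^1(\mu).$$

*Proof.* Let $0<\lambda\le1$. Since local functions form a core, there is a local $f_\lambda$ with $\|\lambda f_\lambda-Lf_\lambda-g\|_\infty\le\lambda$. Taking the inner product with $f_\lambda$ and using Lemma 4.2, we get
$$\lambda\|f_\lambda\|_2^2+\mathcal E(f_\lambda)\le C\mathcal E(f_\lambda)^{1/2}+\lambda\|f_\lambda\|_2 .$$
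So the left side is bounded uniformly in $\lambda$. It follows that $\nabla f_\lambda$ is bounded in $\mathcal H$ and that $\|g+Lf_\lambda\|_2\le C\sqrt\lambda$.

Choose $\lambda_j\to0$ along which $\nabla f_{\lambda_j}$ converges weakly. By Mazur's lemma, there are finite convex combinations $u_k$ of $\{f_{\lambda_j}:j\ge k\}$ whose gradients converge strongly. This gives the first two limits. By Lemma 3.1 with $\kappa=0$, the sequence $u_k\circ T-u_k$ is Cauchy in $L^1(\mu)$. Each of its terms has mean zero. ∎

Fix these objects and define the corrector of particle $i$ by $\chi^i_t=M^i_t(F)-N^i_t$. By (3.4),
$$\chi^i_t=\lim_{k\to\infty}\big[u_k(\xi^i_t)-u_k(\xi^i_0)\big]\quad\text{in }L^2(\mathbb P).\tag{4.1}$$

The next lemma says that both terms of $\chi^i_t$ become small after averaging over the blue particles. For an integer $r\geq0$, let $F^{\le r}$ be the restriction of $F$ to the moves $(x,z)$ with $|x|\le r$, and let $F^{>r}=F-F^{\le r}$.

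**Lemma 4.4.** *For $t\ge1$, $K\ge1$ and $r\geq 0$,*
$$\mathbb E\Big|\sum_{i=1}^KN^i_t\Big|=\mathbb E|W_t-W_0|\le Ct,\tag{4.2}$$
$$\Big\|\frac1K\sum_{i=1}^KM^i_t(F)\Big\|_2\le\sqrt t\,\Big(\sqrt{\tfrac{2r+1}K}\,\|F\|_{\mathcal H}+\|F^{>r}\|_{\mathcal H}\Big).\tag{4.3}$$

*Proof.* Crossings of two blue particles cancel in (3.1), so
$$W_t-W_0=\sum_{1\le i\le K<j}I_t(i,j)-\sum_{j\le0<i\le K}I_t(j,i).$$
For each $\ell\ge1$, each of the two sums contains at most $\ell$ pairs whose labels differ by $\ell$. If such a pair is inverted, one of its two ranks has changed by more than $\ell/2$. Hence
$$\mathbb E|W_t-W_0|\le2\sum_{\ell\ge1}2\ell\,\mathbb P\big(|N_t|>\ell/2\big)\le8\,\mathbb EN_t^2 .$$
Lemma 4.2 now gives (4.2).

By the exclusion rule, at most $2r+1$ particles lie within distance $r$ of a given site. So each clock ring enters at most $2r+1$ of the martingales $M^i(F^{\le r})$. The Cauchy–Schwarz inequality, applied inside the predictable quadratic variation, gives
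$$\mathbb E\Big(\sum_{i=1}^KM^i_t(F^{\le r})\Big)^2\le(2r+1)\,Kt\,\|F\|_{\mathcal H}^2 .$$
The contribution of $F^{>r}$ is bounded by Minkowski's inequality. ∎

On the other hand, the blue particles all have nearly the same corrector as the tagged one. This forces the corrector to be small.

**Lemma 4.5.** *As $t\to\infty$, $\chi^0_t/\sqrt t\to0$ in probability.*

*Proof.* Define $\Gamma(\xi,0)=0$ and $\Gamma(\xi,j+1)-\Gamma(\xi,j)=\gamma(T^j\xi)$ for $j\in\mathbb Z$. For each $j$, the function $u_k\circ T^j-u_k$ converges to $\Gamma(\cdot,j)$ in $L^1(\mu)$. Since $\xi_0$ and $\xi_t$ have law $\mu$, (3.2) and (4.1) give
$$\chi^i_t-\chi^0_t=\Gamma\big(\xi_t,\;i+N^i_t-N^0_t\big)-\Gamma(\xi_0,i)\quad\text{a.s.}\tag{4.4}$$

The map $T$ is ergodic and $\gamma$ has mean zero. By Birkhoff's theorem, for each $\varepsilon>0$ there is an a.s. finite function $Z_\varepsilon$ with
$$|\Gamma(\xi,j)|\le\varepsilon|j|+Z_\varepsilon(\xi)\quad\text{for all }j\in\mathbb Z .$$
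Averaging (4.4) over the blue particles, we obtain
$$|\chi^0_t|\le Y_t+Z_\varepsilon(\xi_t)+Z_\varepsilon(\xi_0),$$
where
$$Y_t=\Big|\frac1K\sum_{i=1}^KM^i_t(F)\Big|+\frac{|W_t-W_0|}K+\varepsilon\Big(2K+|N^0_t|+\frac1K\sum_{i=1}^K|N^i_t|\Big).$$

Take $K=\lceil a\sqrt t\rceil$ with $a\ge1$ fixed. By Lemmas 4.2 and 4.4,
$$\limsup_{t\to\infty}\frac{\mathbb EY_t}{\sqrt t}\le\|F^{>r}\|_{\mathcal H}+\frac Ca+C\varepsilon a .$$
The laws of $Z_\varepsilon(\xi_t)$ and $Z_\varepsilon(\xi_0)$ do not depend on $t$, so these terms vanish after division by $\sqrt t$. Now let $r\to\infty$, then $\varepsilon\to0$, and then $a\to\infty$. ∎

*Proof of Theorem 2.2.* Put $D=\|F\|^2_{\mathcal H}$. By the ergodic theorem for $\xi_t$, almost surely,
$$\frac1t\int_0^t\sum_\alpha c_\alpha F^2(\alpha,\xi_s)\,ds\to D,\qquad \lim_{a\to\infty}\lim_{t\to\infty}\frac1t\int_0^t\sum_\alpha c_\alpha F^2\,\mathbf 1\{|F|>a\}(\alpha,\xi_s)\,ds=0 .$$
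The first limit is convergence of the predictable quadratic variation of $M^0(F)$. The second implies the Lindeberg condition for its jumps. Both hold conditionally on almost every $\eta_0$. The martingale functional central limit theorem [JS, Chapter VIII.3] gives
$$n^{-1/2}M^0_{n\cdot}(F)\Longrightarrow\sqrt D\,B\quad\text{conditionally on almost every }\eta_0 .\tag{4.5}$$

The same argument applies to $M^0(m)$. By Lemma 4.2 with $q=4$ and Kolmogorov's criterion, the processes $n^{-1/2}\int_0^{n\cdot}g(\xi_s)\,ds$ are tight in the space of continuous paths. Since
$$\chi^0_t=M^0_t(F)-M^0_t(m)-\int_0^tg(\xi_s)\,ds,$$
the processes $n^{-1/2}\chi^0_{n\cdot}$ are tight, with continuous limit points. Lemma 4.5 identifies every limit point as zero. So $n^{-1/2}\sup_{t\le n}|\chi^0_t|\to0$ in probability, and (4.5) yields the convergence in the theorem.

It remains to bound $D$ from below. Let
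$$D_*=\inf_{u\text{ local}}\|m+\nabla u\|_{\mathcal H}^2 .$$
Then $D\ge D_*$ by Lemma 4.3. By (3.5), $D_*$ depends on $p$ only through $\bar p$. Since $u\circ T-u+1$ has mean one, Lemma 3.1 with $\kappa=1$ gives $D_*>0$.

If $p$ is symmetric, reversing moves shows that for local $u$,
$$\langle g+Lu_k,u\rangle_\mu=-\tfrac12\langle m+\nabla u_k,\nabla u\rangle_{\mathcal H}.$$
Letting $k\to\infty$, we see that $F$ is orthogonal to all gradients. As $F-m$ is a limit of gradients, $D=D_*$ in this case. Thus $D(p,\rho)\ge D_*=D(\bar p,\rho)>0$. ∎

**Remark 2.** The block must be longer than $\sqrt t$ for (4.2) to be useful. On such a block, Lemma 3.1 alone would bound the variation of the corrector only by the length of the block, which is too large. The gain comes from passing to the limit first, so that the ergodic theorem applies to the single function $\gamma$.

## 5. Current Fluctuations and Functional Central Limit Theorem for $X_t$

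Let $H_t(x)$ be the number of particles that start in $(0,\infty)$ and are in $(-\infty,x]$ at time $t$, minus the number that start in $(-\infty,0]$ and are in $(x,\infty)$ at time $t$. Put
$$h_t(x)=H_t(x)-\rho x+\rho vt,\qquad\bar\eta(x)=\eta(x)-\rho .$$
This agrees with the earlier definition of $h_0$, and $h_t(x)-h_t(x-1)=\bar\eta_t(x)$. Under $\mathbb P$ we have $H_t(X_t)=N_t$, so
$$\rho\,(X_t-vt)=N_t-h_t(X_t).\tag{5.1}$$

The height $H_t(x)$ decreases by one when a particle crosses the cut $(x,x+1)$ to the right, and increases by one at a crossing to the left. So the drift of $h_t(x)$ is $-(J_x-\rho v)$, where
$$J_x=\sum_{z=1}^R\ \sum_{y=x-z+1}^{x}\big[p(z)\eta(y)(1-\eta(y+z))-p(-z)\eta(y+z)(1-\eta(y))\big].$$
Expanding in the centered variables gives
$$J_x-\rho v=\sum_{|k|\le R}d_k\,\bar\eta(x+k)-\sum_{z=1}^R\big(p(z)-p(-z)\big)\sum_{y=x-z+1}^x\bar\eta(y)\bar\eta(y+z),\tag{5.2}$$
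with constants $d_k$ satisfying $\sum_kd_k=v_c$.

The following lemma says that the height travels at the characteristic speed $v_c$, up to an error much smaller than $\sqrt t$.

**Lemma 5.1.** *Under $\bar{\mathbb P}$, for $2\le q<\infty$, $t\ge1$ and $x\in\mathbb Z$,*
$$\big\|h_t(x)-h_0(\lfloor x-v_ct\rfloor)\big\|_q\le C_q\,t^{5/12}.$$

*Proof.* Let $\Phi$ be a fixed smooth nonincreasing function, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $k=t^{5/6}$ and $\ell=\lceil t^{1/3}\rceil$, and define
$$\Phi_s(w)=\Phi\Big(\frac{w-x+v_c(t-s)}k\Big),\qquad\varphi_s(w)=\Phi_s(w)-\Phi_s(w+1),\qquad G_s=\sum_w\varphi_s(w)h_s(w).$$
The weights $\varphi_s$ are nonnegative, sum to one, are at most $C/k$, and are supported on $O(k)$ consecutive sites.

Both $G_t-h_t(x)$ and $G_0-h_0(\lfloor x-v_ct\rfloor)$ are sums of $O(k)$ independent, centered, bounded variables. Their $L^q$ norms are at most $C_q\sqrt k=C_qt^{5/12}$. It remains to bound $G_t-G_0$.

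The martingale part of $G$ has jumps of size $O(1/k)$ at total rate $O(k)$. Its $L^q$ norm at time $t$ is at most $C_q\sqrt{t/k}$. After summation by parts, the drift of $G$ is
$$\sum_w\partial_s\Phi_s(w)\,\bar\eta_s(w)-\sum_w\varphi_s(w)\big(J_w(\eta_s)-\rho v\big).$$
We have $\partial_s\Phi_s(w)=v_c\varphi_s(w)+O(k^{-2})$. By (5.2), the linear terms of the drift therefore cancel, up to coefficients of size $O(k^{-2})$ on $O(k)$ sites. Their time integral has $L^q$ norm at most $C_qtk^{-3/2}$.

The rest of the drift is a sum, over $1\le z\le R$, of terms
$$\sum_ya_s(y)\,\bar\eta(y)\bar\eta(y+z),\qquad a_s(y)=\big(p(z)-p(-z)\big)\big(\Phi_s(y)-\Phi_s(y+z)\big).$$
Here $|a_s|\le C/k$, and $a_s$ is supported on $O(k)$ consecutive sites. We write each such term as $Q_s+V_s$, where
$$Q_s=\sum_ya_s(y)\,\bar\eta(y)\,\frac1\ell\sum_{j=0}^{\ell-1}\bar\eta(y+z+j).$$

The function $Q_s$ is a multilinear polynomial of degree two in independent Bernoulli variables, with $\|Q_s\|_2\le C(k\ell)^{-1/2}$. By hypercontractivity [O, Chapter 10], its $L^q$ norm is at most $C_q\|Q_s\|_2$. Hence
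$$\Big\|\int_0^tQ_s(\eta_s)\,ds\Big\|_q\le C_q\,t\,(k\ell)^{-1/2}\le C_qt^{5/12}.$$

For $V_s$ we use the identity
$$\bar\eta(w)-\frac1\ell\sum_{j=0}^{\ell-1}\bar\eta(w+j)=\sum_{j=0}^{\ell-2}\Big(1-\frac{j+1}\ell\Big)\big(\eta(w+j)-\eta(w+j+1)\big).$$
It gives
$$V_s=\sum_w\beta_{s,w}(\eta)\big(\eta(w)-\eta(w+1)\big).$$
Here $\beta_{s,w}$ depends only on sites strictly to the left of $w$, satisfies $|\beta_{s,w}|\le C\ell/k$, and vanishes for all but $O(k)$ values of $w$.

Let $f$ be local and put $f^w(\eta)=f(\eta^{w,w+1})$. The change of variables $\eta\mapsto\eta^{w,w+1}$ gives
$$\big|\big\langle\beta_{s,w}\,(\eta(w)-\eta(w+1)),f^2\big\rangle_{\nu_\rho}\big|\le\|\beta_{s,w}\|_\infty\,\|f\|_2\,\|f-f^w\|_2 .$$
The transposition of $w$ and $w+1$ is a translate of a fixed product of transpositions along bonds of $\mathcal G$. So $\sum_w\|f-f^w\|_2^2\le C\mathcal D(f)$, where
$$\mathcal D(f)=\frac12\sum_{\{y,y'\}}\bar p(y'-y)\int\big(f(\eta^{y,y'})-f(\eta)\big)^2d\nu_\rho$$
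is the Dirichlet form of $\eta_t$. By the Cauchy–Schwarz inequality, Lemma 4.1 applies with $A=C\ell/\sqrt k$. Thus
$$\Big\|\int_0^tV_s(\eta_s)\,ds\Big\|_q\le C_q\,\ell\sqrt{t/k}\le C_qt^{5/12}.$$
Adding the estimates proves the lemma. ∎

*Proof of Theorem 2.3.* The jump attempts of the tagged particle form a Poisson process. So there is a constant $A\ge|v|$ such that the event
$$E_n=\Big\{\sup_{t\le n}|X_t|\le An\Big\}$$
fails with probability exponentially small in $n$. Define
$$\Delta_n=\sup_{t\le n}\ \max_{|x|\le An}\big|h_t(x)-h_0(\lfloor x-v_ct\rfloor)\big| .$$

There are $O(n^2)$ pairs $(t,x)$ with integer $t$ in this range, and we apply Lemma 5.1 to each with $q=48$. Between consecutive integer times, the quantity inside the absolute value changes by at most a constant plus the number of clock rings across the cut $(x,x+1)$. That number is Poisson with bounded mean. Since $\mathbb P\le\rho^{-1}\bar{\mathbb P}$, we obtain under $\mathbb P$
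$$\|\Delta_n\|_{48}\le Cn^{2/48+5/12}=Cn^{11/24}.\tag{5.3}$$

Let $S_n=\max\{|h_0(y)|:|y|\le(A+|v_c|)n+1\}$. Doob's inequality gives $\|S_n\|_4\le C\sqrt n$. On $E_n$, (5.1) gives for all $t\le n$
$$\big|\rho(X_t-vt)-N_t+h_0(\lfloor X_t-v_ct\rfloor)\big|\le\Delta_n ,\tag{5.4}$$
and in particular
$$\rho\,|X_t-vt|\le|N_t|+S_n+\Delta_n .\tag{5.5}$$
By Theorem 2.2, (5.3) and (5.5), the variables $n^{-1/2}\sup_{t\le n}|X_t-vt|$ are tight.

Since $v-v_c=\rho b$, the points $X_t-v_ct$ and $\rho bt$ are within $O(\sqrt n)$ of each other in probability, uniformly in $t\le n$. By Donsker's theorem, $y\mapsto n^{-1/2}h_0(\lfloor ny\rfloor)$ converges to a continuous process on bounded intervals. Therefore
$$n^{-1/2}\sup_{t\le n}\big|h_0(\lfloor X_t-v_ct\rfloor)-h_0(\lfloor\rho bt\rfloor)\big|\to0\quad\text{in probability.}$$
Together with (5.3) and (5.4), this proves the theorem. ∎

*Proof of Theorem 2.1.* The process $n^{-1/2}h_0(\lfloor\rho bn\cdot\rfloor)$ is a function of $\eta_0$. It converges to a Brownian motion with variance
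$$\rho|b|\cdot\rho(1-\rho)=\rho^2(1-\rho)|b| .$$
By Theorem 2.2, it converges jointly with $n^{-1/2}N_{n\cdot}$, and the two limits are independent. Theorem 2.3 then gives the invariance principle, with
$$\sigma^2=\frac{D+\rho^2(1-\rho)|b|}{\rho^2}=(1-\rho)|b|+\frac D{\rho^2}.$$

For the variance, take $n=t$ in (5.5). Lemma 4.2, (5.3) and the bound on $S_n$ give
$$\|(X_t-vt)\mathbf 1_{E_t}\|_4\le C\sqrt t .$$
The contribution of $E_t^c$ tends to zero, by the Cauchy–Schwarz inequality and the Poisson bound on the number of jumps. So $(X_t-vt)^2/t$ is uniformly integrable for $t\geq1$, and the first two moments of $(X_t-vt)/\sqrt t$ converge to $0$ and $\sigma^2$. ∎

**Remark 3.** The proof gives $D$ as the squared norm of $F$ and bounds it from below, but it gives no closed formula. The conditional convergence in Theorem 2.2 holds in probability with respect to $\eta_0$. We do not prove an almost sure version.

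## References

[A] R. Arratia, The motion of a tagged particle in the simple symmetric exclusion system on $\mathbb Z$, *Ann. Probab.* 11 (1983).

[ACDS] S. Andres, A. Chiarini, J.-D. Deuschel, M. Slowik, Quenched invariance principle for random walks with time-dependent ergodic degenerate weights, *Ann. Probab.* 46 (2018).

[B] M. Biskup, An invariance principle for one-dimensional random walks among dynamical random conductances, *Electron. J. Probab.* 24 (2019).

[FF] P. A. Ferrari, L. R. G. Fontes, Current fluctuations for the asymmetric simple exclusion process, *Ann. Probab.* 22 (1994).

[G] P. Gonçalves, Central limit theorem for a tagged particle in asymmetric simple exclusion, *Stochastic Process. Appl.* 118 (2008).

[GJ] P. Gonçalves, M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, *Arch. Ration. Mech. Anal.* 212 (2014).

[JS] J. Jacod, A. N. Shiryaev, *Limit Theorems for Stochastic Processes*, 2nd ed., Springer, 2003.

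[K] C. Kipnis, Central limit theorems for infinite series of queues and applications to simple exclusion, *Ann. Probab.* 14 (1986).

[KL] C. Kipnis, C. Landim, *Scaling Limits of Interacting Particle Systems*, Springer, 1999.

[KLO] T. Komorowski, C. Landim, S. Olla, *Fluctuations in Markov Processes*, Springer, 2012.

[KV] C. Kipnis, S. R. S. Varadhan, Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions, *Comm. Math. Phys.* 104 (1986).

[L] T. M. Liggett, *Stochastic Interacting Systems: Contact, Voter and Exclusion Processes*, Springer, 1999.

[LOY] C. Landim, S. Olla, H.-T. Yau, Convection–diffusion equation with space–time ergodic random flow, *Probab. Theory Related Fields* 112 (1998).

[O] R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.

[Q] J. Quastel, Diffusion of color in the simple exclusion process, *Comm. Pure Appl. Math.* 45 (1992).

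[R] F. Rezakhanlou, Propagation of chaos for symmetric simple exclusions, *Comm. Pure Appl. Math.* 47 (1994).

[Sa] E. Saada, A limit theorem for the position of a tagged particle in a simple exclusion process, *Ann. Probab.* 15 (1987).

[Se1] S. Sethuraman, Diffusive variance for a tagged particle in $d\le2$ asymmetric simple exclusion, *ALEA Lat. Am. J. Probab. Math. Stat.* 1 (2006).

[Se2] S. Sethuraman, Notes on hydrodynamic limits and related topics, arXiv:2608.20252 (2026).

[SVY] S. Sethuraman, S. R. S. Varadhan, H.-T. Yau, Diffusive limit of a tagged particle in asymmetric simple exclusion processes, *Comm. Pure Appl. Math.* 53 (2000).

[V] S. R. S. Varadhan, Self diffusion of a tagged particle in equilibrium for asymmetric mean zero random walk with simple exclusion, *Ann. Inst. H. Poincaré Probab. Statist.* 31 (1995).

[W] Z. Wang, A driven tagged particle in symmetric exclusion processes with removals, arXiv preprint (2017, revised 2019).
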